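# Stein fillings of planar contact 3-manifolds are finite up to Luttinger surgery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a mapping class of a planar surface has finitely many factorizations into positive Dehn twists, up to Hurwitz moves and partial conjugations. It follows that the Stein fillings of a planar contact 3-manifold, of which there may be infinitely many, all arise from finitely many by Luttinger surgery.

## 1. Introduction

Suppose that $\Sigma$ is a compact oriented surface of genus zero with $n$ boundary components, and write $\Gamma_\Sigma$ for its mapping class group relative to the boundary. Collapsing each boundary circle to a puncture gives a sphere $S$, with pure mapping class group $G$. Our aim is to explain how one element of $\Gamma_\Sigma$ can have infinitely many positive factorizations, and to deduce a finiteness theorem for symplectic fillings.

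A product $g_1\cdots g_k$ can be rewritten by Hurwitz moves and by simultaneous conjugation. It can also be changed by a *partial conjugation*, which conjugates $g_1,\dots,g_j$ by an element $z$ commuting with $g=g_1\cdots g_j$. We call this move *elementary* if $z^{\pm1}$ is a Dehn twist about a curve fixed by $g$, or a pseudo-Anosov component of $g$. Two tuples are *equivalent* if they are related by Hurwitz moves, simultaneous conjugations and elementary partial conjugations.

**Theorem 1.1.** *Let $C_0,\dots,C_k$ be conjugacy classes of $G$. The tuples $(g_1,\dots,g_k)$ with $g_j\in C_j$ and $g_1\cdots g_k\in C_0$ lie in finitely many equivalence classes.*

Specializing to Dehn twists gives:

**Theorem 1.2.** *Each $\varphi\in\Gamma_\Sigma$ has, up to equivalence, finitely many factorizations into positive Dehn twists about homotopically nontrivial curves.*

A torus in a Lefschetz fibration is *fibered* if it is swept out by a curve in the fiber over an embedded loop in the base. Our application is the following.

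**Theorem 1.3.** *Let $(Y,\xi)$ be a closed contact 3-manifold supported by a planar open book. There is a finite list of Stein fillings of $(Y,\xi)$ from which every minimal strong filling, and in particular every Stein filling, is obtained by symplectic deformations and Luttinger surgeries along fibered Lagrangian tori.*

By a theorem of Wendl [We], the minimal fillings of a planar contact manifold correspond to the positive factorizations of the monodromy of any one planar open book. Their Betti numbers are therefore bounded [Pl], and Lisi and Wendl [LW] conjectured that there are finitely many up to deformation. This became Problem 4.105 of the K3 list. Baykur [Ba] recently disproved the conjecture, and Ozbagci [Oz] then found infinite families of rational homology ball fillings.

Baykur's fillings differ by fibered Luttinger surgeries, and he asked whether finiteness holds modulo such surgeries. Theorem 1.3 gives a positive answer, with one qualification. In Baykur's examples the surgery curve lies in a fiber, whereas we also allow it to run in the direction of the base. Surgeries of this second kind are unnecessary for $n\le5$ (Corollary 5.2). For larger $n$ we do not know whether they can be avoided in Theorem 1.3. The corresponding moves cannot be avoided in Theorem 1.1 (Example 2.1).

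Section 2 collects the coarse geometry we need. In Section 3 we pass to limiting real trees and attach a subsurface, called a support, to suitable segments of these trees. Section 4 proves Theorems 1.1 and 1.2 by shortening a long tuple inside one support. Section 5 realizes the moves as Luttinger surgeries.

The closest earlier results are the finiteness theorems of Bowditch [Bo] and Dahmani and Fujiwara [DF] for purely pseudo-Anosov subgroups, a hypothesis which excludes the tori of interest here. Our overall scheme is the shortening argument of Rips and Sela [RS]. The use of real trees to study sequences of homomorphisms to mapping class groups is due to Behrstock, Druţu and Sapir [BDS], and our supports play the role of the subsurfaces indexing their trees. The difficulty is that several trees are present at once, and we must shorten in one without lengthening in the others.

## 2. Preliminaries

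For $n\le 3$ the group $G$ is trivial and $\Sigma$ has finitely many curves, so we assume $n\ge4$. We use the splitting $\Gamma_\Sigma\cong G\times\mathbb Z^n$, whose second factor is generated by the boundary twists (see [FM, Chapters 3 and 9]).

### 2.1. Planar mapping classes

Curves in $S$ are essential and nonperipheral. Each curve partitions the punctures, and $G$ preserves this partition. Disjoint curves with the same partition are isotopic. So an element of $G$ which preserves a multicurve fixes each of its curves and their sides. Moreover, a periodic class of a sphere fixing three points is trivial.

The Nielsen–Thurston decomposition therefore writes $g\in G$ as a product of powers of twists about disjoint fixed curves and of pseudo-Anosov maps of disjoint subsurfaces. The latter are the *components* of $g$. They are defined up to boundary twists. The same applies in $\Gamma_\Sigma$. Twists about curves fixed by $g$, components of $g$, and their inverses are called *elementary for $g$*.

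**Example 2.1.** Take $n=6$ and a curve $c$ cutting $S$ into two four-holed spheres, so that $G$ contains $F_2\times F_2$. Let $B$ be a four-punctured sphere and $\rho:\pi_1B\to F_2$ an injection with purely pseudo-Anosov image. The representations $(\rho\circ f_*,\rho)$, for pure mapping classes $f$ of $B$, have fixed peripheral conjugacy classes.

The only curve fixed by a nontrivial element of the image is $c$, and twisting about $c$ changes neither factor. Hurwitz moves reparametrize both factors at once. Finally, the conjugacy class of $\rho\circ f_*$ determines $f$ up to finite ambiguity, since the image of $\rho$ has finite index in its normalizer. Theorem 1.1 would thus fail without conjugation by components.

### 2.2. Subsurface projections

A *domain* is $S$, an essential connected subsurface other than a pair of pants, or an annulus about a curve. A domain $V$ has a curve graph $\mathcal C(V)$ and a projection distance $d_V$. For an annulus, $\partial V$ denotes the core. A multicurve *cuts* $V$ if it has nonempty projection to $V$, and *misses* $V$ otherwise.

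Given domains $U$ and $V$, exactly one of the following holds: $V$ is nested in $U$, written $V\subseteq U$; they are disjoint, written $V\perp U$; or $\partial U$ cuts $V$. Annuli about the boundary curves of a nonannular $U$ count as disjoint from $U$.

Let $\mathcal M$ be the $G$-orbit of a complete marking. The group $G$ acts freely on it, and we call its elements *markings*. A constant is *universal* if it depends only on $S$. The letter $C$ denotes universal constants, and $A\lesssim A'$ means $A\le CA'+C$. We put $[t]_K=t$ for $t\ge K$ and $[t]_K=0$ otherwise.

We use the following results of Masur and Minsky [MM1, MM2], Behrstock [Be], and Behrstock and Minsky [BM].

**(F1)** The graphs $\mathcal C(V)$ are uniformly hyperbolic, and are quasi-lines for annuli. Pseudo-Anosov maps, and Dehn twists on their annuli, have stable translation length bounded below by a positive universal constant. Disjoint curves cutting $V$ are at $d_V$-distance at most $C$.

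**(F2)** For each sufficiently large $K$, the sum $\sum_{V\subseteq U}[d_V(x,y)]_K$ is comparable to the distance between the projections of $x$ and $y$ to the marking graph of $U$. Mapping classes supported in $U$ act coboundedly on that graph. For an annulus, the marking graph means $\mathcal C(U)$.

**(F3)** If $V\subsetneq U$ and $d_V(x,y)>C$, then every geodesic from $x$ to $y$ in $\mathcal C(U)$ has a vertex missing $V$.

**(F4)** If $\partial U$ cuts $V$ and $\partial V$ cuts $U$, then $\min\{d_U(x,\partial V),d_V(x,\partial U)\}\le C$.

**(F5)** For a suitable universal $C_*$, say that $p$ is *between* $x$ and $y$ if
$$d_V(x,p)+d_V(p,y)\le d_V(x,y)+C_*\quad\text{for all }V.$$
Any two markings are joined by a *monotone path*: a uniform discrete quasigeodesic on which the middle one of any three points is between the other two. Any three markings have a *median*, which is between each pair.

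For a geodesic $\ell$ in a curve graph, let $\operatorname{pos}(x)\in\mathbb R$ be the parameter of a closest point of $\ell$ to $x$. By hyperbolicity, $\operatorname{pos}$ is coarsely Lipschitz. Positions along a geodesic $[x,y]$ stay within $C$ of the interval from $\operatorname{pos}(x)$ to $\operatorname{pos}(y)$. Away from the ends of that interval, $[x,y]$ runs within $C$ of $\ell$.

### 2.3. An additive metric

A *color* is a $G$-orbit of domains. There are finitely many colors. If $\partial V$ and $g\partial V$ are disjoint, they coincide curve by curve, and so $gV=V$. Thus *distinct domains of the same color have intersecting boundaries*.

This allows us to apply the construction of Bestvina, Bromberg and Fujiwara [BBF]. For each sufficiently large $K$, it gives for each color $\mathbf Y$ a geodesic hyperbolic $G$-space $\mathcal C(\mathbf Y)$ and an equivariant map $\mathcal M\to\mathcal C(\mathbf Y)$. For some $K'\ge K$, the induced pseudometric satisfies
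$$\sum_{V\in\mathbf Y}[d_V(x,y)]_{K'}\ \lesssim\ d_{\mathbf Y}(x,y)\ \lesssim\ \sum_{V\in\mathbf Y}[d_V(x,y)]_{K}.\tag{1}$$
By Hagen and Petyt [HP], these maps can be taken to coarsely preserve medians. Hence
$$d_{\mathbf Y}(x,p)+d_{\mathbf Y}(p,y)\le d_{\mathbf Y}(x,y)+C\quad\text{if $p$ is between $x$ and $y$.}\tag{2}$$

The constants in (1) and (2) depend on $K$, but the bounds on individual distances $d_V$ below do not. We fix $K$ much larger than all of those bounds and put
$$D=\sum_{\mathbf Y}d_{\mathbf Y}.$$
By (F2), this $G$-invariant pseudometric is comparable to the word metric, so its balls are finite.

## 3. Supports

### 3.1. Inner and outer distance

**Lemma 3.1.** *Suppose $p$ is between $a$ and $b$, and that $d_U(a,p)$ and $d_U(p,b)$ are sufficiently large. Then $d_V(p,\partial U)\le C$ for every $V$ cut by $\partial U$.*

*Proof.* If $U\subsetneq V$, then by (F3) both $[a,p]$ and $[p,b]$ pass near $\partial U$ in $\mathcal C(V)$. Betweenness forces $p$ to be near $\partial U$.

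Otherwise (F4) applies. Either the conclusion holds at once, or $d_U(p,\partial V)\le C$. In the second case $a$ and $b$ are far from $\partial V$ in $\mathcal C(U)$. Both are then near $\partial U$ in $\mathcal C(V)$, and so is $p$. ∎

Let $Q(U)$ be the set of markings satisfying the conclusion of the lemma. We take the constant large enough that $Q(U)$ also contains every marking between two points $p$ as in the lemma. The stabilizer of $U$ preserves $Q(U)$.

Call a color *inner* if it has a member nested in $U$, and *outer* otherwise. Write $D=D_{\rm in}+D_{\rm out}$ accordingly. An inner color has no member disjoint from $U$. So, for points of $Q(U)$, the sums in (1) involve only domains $V\subseteq U$ for inner colors, and only domains $V\perp U$ for outer colors.

**Lemma 3.2.** *Let $x,y,x_j,y_j\in Q(U)$, with $1\le j\le4$. If $d_V(x,y)\le\sum_jd_V(x_j,y_j)+C$ for every $V\subseteq U$, then $D_{\rm in}(x,y)\lesssim\sum_jD_{\rm in}(x_j,y_j)$.*

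*Proof.* By (1) and (F2), $D_{\rm in}$ is comparable on $Q(U)$ to the sum in (F2), for any large threshold. Use a sufficiently higher threshold for $(x,y)$ than for the pairs $(x_j,y_j)$. ∎

**Lemma 3.3.** *If $g$ preserves $U$, there is an element $g^U$, supported in $U$ and a product of elements elementary for $g$, such that for all $x\in Q(U)$,*
$$D_{\rm in}(g^Ux,gx)\le C,\qquad D_{\rm out}(g^Ux,x)\le C.$$

*Proof.* If $U$ is an annulus, take the power of its twist nearest to the translation number of $g$ on $\mathcal C(U)$. Otherwise take the part of $g$ supported in $U$, and multiply it by twists about $\partial U$ so that its translation number on each boundary annulus is bounded.

In both cases $d_V(g^Ux,gx)\le C$ for $V\subseteq U$, and $d_V(g^Ux,x)\le C$ for $V\perp U$. Now apply (1). ∎

The next lemma is a form of the conjugacy bound [MM2, Theorem 7.2]. We include a proof because we need powers of $g$, rather than arbitrary elements of its centralizer.

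**Lemma 3.4.** *Suppose $g$ preserves $U$ and is pseudo-Anosov on it. For $x,y\in Q(U)$ there is $m\in\mathbb Z$ with*
$$D_{\rm in}(x,g^my)\lesssim D_{\rm in}(x,gx)+D_{\rm in}(y,gy).$$

*Proof.* Measure positions along a geodesic joining the fixed points of $g$ on the boundary of $\mathcal C(U)$. If $\lambda$ is the translation length, then $g^m$ changes positions by $m\lambda$, up to a universal error. Replace $y$ by a suitable $g^my$, so that the positions of $x$ and $y$ differ by at most $\lambda+C$.

By (F1) there is a universal $r$ for which the geodesics $[g^rx,g^ry]$ and $[g^{-r}x,g^{-r}y]$ are far apart. For $V\subsetneq U$, at least one of them is far from $\partial V$. So (F3) gives, for one choice of sign,
$$d_V(x,y)\le d_V(x,g^{\pm r}x)+d_V(y,g^{\pm r}y)+C.$$
This also holds for $V=U$, because $d_U(w,g^rw)$ is, up to $C$, the sum of $r\lambda$ and twice the distance from $w$ to the axis. Apply Lemma 3.2. ∎

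### 3.2. Segments in the limit tree

Fix a nonprincipal ultrafilter and numbers $L_i\to\infty$. From now on markings, domains, paths and group elements are sequences indexed by $i$, and assertions about them are meant for almost all $i$. A sequence of numbers is *infinite* if its ultralimit is $+\infty$. We write $\bar D=\lim D/L_i$, and similarly $\bar D_{\rm in}$, $\bar D_{\rm out}$ and $\bar d_{\mathbf Y}$.

Fix a color $\mathbf Y$ and a monotone path $h$ of length $O(L_i)$. The ultralimit of the spaces $\mathcal C(\mathbf Y)$, scaled by $1/L_i$ and based at the start of $h$, is a real tree $T$. A marking *lies over* its image in $T$. By (2), the path $h$ traverses a segment of $T$ monotonically, and all the barred distances are additive along $h$.

**Definition 3.5.** Let $\sigma$ be a nondegenerate segment in the image of $h$. A domain $U$ is a *support* of $\sigma$ along $h$ if $\mathbf Y$ is inner for $U$, and $d_U(a,b)$ is infinite whenever $a,b\in h$ lie over distinct interior points of $\sigma$.

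By Lemma 3.1, all points of $h$ over the interior of $\sigma$ then belong to $Q(U)$.

**Lemma 3.6.** *A segment has at most one support along $h$. Every nondegenerate segment in the image of $h$ has a nondegenerate subsegment with a support.*

*Proof.* Two supports $U$ and $U'$ are not disjoint, since both contain domains of color $\mathbf Y$. If $\partial U$ cut $U'$, then $d_{U'}$ would be bounded on $Q(U)$, which it is not. By symmetry, $U=U'$.

For existence, call a subpath *long* if its image in $T$ is nondegenerate. Call $V\in\mathbf Y$ *active* on a subpath if $d_V(a,b)\ge K$ for two of its points. By (1), each long subpath has an active domain.

Choose a domain $W$ of least complexity which contains all active domains of some long subpath over the given segment. Here annuli have the lowest complexity. We claim that $W$ supports the image of this subpath.

Suppose not. Then $d_W(a,b)$ is bounded for a smaller long subpath, with ends $a$ and $b$. If $W$ had color $\mathbf Y$, it would be the only active domain, contradicting (1). So all active domains are properly nested in $W$. A geodesic from $a$ to $b$ in $\mathcal C(W)$ has a bounded number $m$ of vertices, and by (F3) each active domain is missed by one of them.

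Cut the subpath into $2m+1$ long pieces. Two odd-numbered pieces have active domains $V_1$ and $V_3$ missed by the same vertex $c$. Let $V_2$ be any active domain of a fixed piece between them. Choose points $a_1\le b_1\le a_2\le b_2\le a_3\le b_3$ with $d_{V_j}(a_j,b_j)\ge K$.

Suppose that $c$ cuts $V_2$. Then $V_2$ differs from $V_1$ and $V_3$, so (F4) applies. If $d_{V_2}(a_1,\partial V_1)>C$, then $\partial V_2$ is near $a_1$ in $\mathcal C(V_1)$, hence far from $a_2$ and $b_2$. Both of these are then near $\partial V_1$ in $\mathcal C(V_2)$, which is impossible. Thus $d_{V_2}(a_1,\partial V_1)\le C$, and likewise $d_{V_2}(b_3,\partial V_3)\le C$. As $c$ is disjoint from $\partial V_1$ and $\partial V_3$, this bounds $d_{V_2}(a_1,b_3)$ by a constant much smaller than $K$. That contradicts monotonicity.

So $c$ misses every active domain of the middle piece. These domains pairwise intersect, so they all lie in one component of $W\setminus c$, or all equal the annulus about $c$. This contradicts the choice of $W$. ∎

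### 3.3. Independence of the path

Let $U$ support $\sigma$ along $h$. Order $\sigma$ in the direction of $h$, and measure positions along a geodesic $\ell\subset\mathcal C(U)$ joining the ends of $h$.

**Lemma 3.7.** *If $p$ and $q$ are any markings over interior points $t<t'$ of $\sigma$, then $\operatorname{pos}(q)-\operatorname{pos}(p)$ is infinite.*

*Proof.* Choose $a_0,a_1,a_2,a_3\in h$ over points $t=t_0<t_1<t_2<t_3<t'$. The difference $\operatorname{pos}(a_3)-\operatorname{pos}(a_2)$ is infinite. By symmetry, it therefore suffices to show that $\operatorname{pos}(p)<\operatorname{pos}(a_2)$.

Suppose otherwise. We check that $a_1$ is within $C$ of a geodesic from $a_0$ to $p$ in $\mathcal C(V)$, for every $V\subseteq U$. This is clear if $V=U$ or if $d_V(a_0,a_1)\le C$. In the remaining case, (F3) places $\partial V$ near $[a_0,a_1]$ in $\mathcal C(U)$, and so far from $[a_2,p]$. Then $d_V(a_2,p)\le C$, and the assertion follows from monotonicity of $h$.

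Let $w$ be a median of $a_0,a_1,p$. It lies in $Q(U)$, and $d_V(w,a_1)\le C$ for all $V\subseteq U$. By Lemma 3.2, $\bar d_{\mathbf Y}(w,a_1)=0$. Now (2) gives
$$0=\bar d_{\mathbf Y}(a_0,p)\ge\bar d_{\mathbf Y}(a_0,w)=\bar d_{\mathbf Y}(a_0,a_1)>0,$$
a contradiction. ∎

**Lemma 3.8.** *Let $h'$ be another monotone path of length $O(L_i)$ whose image contains $\sigma$. Then $U$ supports $\sigma$ along $h'$. Moreover, if $a^-,a,a^+\in h$ lie over interior points $t^-<t<t^+$ of $\sigma$, and $p\in h'$ lies over $t$, then*
$$\bar D_{\rm in}(a,p)\le C\,\bar D_{\rm in}(a^-,a^+).$$

*Proof.* The first assertion follows from Lemma 3.7. For the second, choose $p^\pm\in h'$ over $t^\pm$. The positions of $a$ and $p$ are infinitely greater than those of $a^-,p^-$, and infinitely smaller than those of $a^+,p^+$. Since $p$ is near $[p^-,p^+]$, it is near $\ell$. Hence $d_U(a,p)\le d_U(a^-,a^+)+C$.

If $V\subsetneq U$ and $d_V(a,p)>C$, then $\partial V$ is near $[a,p]$. It is therefore far from $[a^-,p^-]$ and $[a^+,p^+]$, so $d_V(a^\pm,p^\pm)\le C$. Monotonicity of the two paths gives $d_V(a,p)\le2d_V(a^-,a^+)+C$. Apply Lemma 3.2. ∎

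Let $Z_U$ be the completion of the metric quotient of $(Q(U),\bar D_{\rm in})$, with infinite distances allowed. The *jump* at an interior point $t$ of $\sigma$ is the infimum of $\bar D_{\rm in}(a^-,a^+)$, over points of $h$ lying over $t^-<t<t^+$. By additivity, the jumps sum to at most the $\bar D$-length of $h$.

Call $t$ *regular* if its jump is zero. All but countably many points are regular. The points of $h$ over a regular $t$ define a single point $\zeta(t)\in Z_U$. The function $\zeta$ has one-sided limits everywhere, and the jump is the distance between them. Lemma 3.8 now gives:

**Corollary 3.9.** *The support of $\sigma$, the jumps and the function $\zeta$ do not depend on the monotone path. For regular $t\ne t'$, the distance from $\zeta(t)$ to $\zeta(t')$ is at least $d_T(t,t')>0$.* ∎

## 4. Shortening a tuple

### 4.1. Decorated bundles

Theorem 1.1 is trivial for $k\le1$, so let $k\ge2$. A tuple up to simultaneous conjugation is the same as a flat $G$-bundle $E$ over a sphere $B$ with $k+1$ punctures. Over each point of $B$ we have a copy of $\mathcal M$ and of the set of domains. A path $\beta$ gives a transport map $\tau_\beta$ from the objects over its end to those over its start. We identify fibers over an edge or a triangle by transport.

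Let $\gamma\subset B$ be a simple closed curve with holonomy $g$, and let $z$ be a product of elements elementary for $g$. Since $z$ commutes with $g$, it extends to a parallel family along $\gamma$. To *twist* $E$, cut along $\gamma$ and reglue by $z$. This inserts $z^{\pm1}$ into transport at each crossing of $\gamma$.

After Hurwitz moves, $\gamma$ encloses the first $j$ punctures, and the twist is a sequence of elementary partial conjugations. It therefore suffices to prove finiteness of bundles up to twisting.

Fix an ideal triangulation of $B$. A *decoration* of $E$ is a marking over each end of each edge, such that the two markings at each corner of a triangle are at $D$-distance at most $R$. We fix $R$ in terms of $C_0,\dots,C_k$ so that decorations exist. Indeed, one can transport around each puncture a marking of least displacement for the peripheral holonomy. The markings sit close to the punctures, so a twist carries decorations to decorations.

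The *length* of a decorated bundle is the sum, over the edges, of the $D$-distance between the two end markings. There are finitely many decorated bundles of bounded length. For the markings trivialize their fibers, and the transports along edges and across corners then lie in a finite subset of $G$ and determine $E$.

Suppose that Theorem 1.1 fails. Choose decorated bundles $E_i$ in distinct twisting classes, each of least length $L_i$ in its class. Then $L_i\to\infty$, and we use these numbers as the scales in Section 3.2. Join the end markings of each edge $e$ by a monotone path $h_e$.

We will contradict the following consequence of minimality.

**Observation 4.1.** *Twist $E$ finitely many times, along curves which meet the edges only inside finitely many disjoint arcs $a$. For each arc choose points $p_a\le q_a$ on the path of its edge, with the pairs occurring in the same order as the arcs. Place $p_a$ and $q_a$ over the start and end of $a$. If $\tau'$ is the new transport, then*
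$$\sum_a\bar D(p_a,\tau'_aq_a)\ \ge\ \sum_a\bar D(p_a,q_a).$$

*Proof.* By additivity, the old rescaled length is the right-hand sum plus the lengths of the intervening subpaths. By the triangle inequality, the new rescaled length is at most the left-hand sum plus the same terms. It is at least the old one by minimality. ∎

### 4.2. The leaves of a color

The total rescaled length is $1$. So for some color $\mathbf Y$, the segments $I_e$ traversed by the paths $h_e$ in the limit trees are not all degenerate. Over each triangle the three segments form a tripod, since the discrepancies $R$ vanish in the limit.

Draw $I_e$ inside $e$. For each leg of each tripod, join its two copies by a band of parallel arcs across the corresponding corner. This gives a measured foliation of part of $B$.

From an interior point of $I_e$ one can follow a half-leaf in either direction. We say that it *stops* if it arrives at the center of the tripod it is about to enter. Let $F$ consist of the endpoints of the $I_e$ and the points both of whose half-leaves stop. This set is finite.

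The decomposition of a measured foliation into periodic and minimal components ([FLP, Exposé 9], [St, §11]) leaves two possibilities.

1. There is a closed leaf.
2. There is a nonempty set $\mathcal A$ of components of $\bigsqcup I_e\setminus F$, whose union is saturated by leaves, such that each half-leaf in this union which does not stop is dense in it.

By Corollary 3.9, *supports, jumps and $\zeta$ are preserved by transport across a band*. We exclude the two possibilities in turn.

**Lemma 4.2.** *There is no closed leaf.*

*Proof.* A closed leaf lies in an annulus of closed leaves. By Lemma 3.6, we may choose a narrower annulus whose cross-section $\sigma\subset I_e$ has a support $U$. Let $\gamma$ be its core and $g$ the holonomy.

Transport around the annulus shows that $g$ fixes $\sigma$ pointwise, preserves $U$, and fixes $\zeta(t)$ for every regular $t$. Choose $p,q\in h_e$ over regular points on opposite sides of $\gamma$. Then
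$$\bar D_{\rm in}(p,gp)=\bar D_{\rm in}(q,gq)=0,\qquad \bar D_{\rm in}(p,q)>0.$$

We claim that there is a product $z$ of elements elementary for $g$ with
$$\bar D_{\rm in}(p,zq)=0,\qquad \bar D_{\rm out}(q,zq)=0.\tag{3}$$

If $U$ is an annul, a power of its twist will do. If $U$ is not an annulus and $g$ is the identity on $U$, use (F2) to find $w$, supported in $U$, with $D_{\rm in}(p,wq)\le C$. Put $z=w^U$, which is a product of twists about curves fixed by $g$. If $g$ is pseudo-Anosov on $U$, take $m$ from Lemma 3.4 and put $z=(g^m)^U$. This is a power of a component of $g$ times twists about $\partial U$.

No other case occurs. Otherwise $g$ preserves a domain $V\subsetneq U$ on whose curve graph it acts with positive translation length. By (F1) there is a universal $r$ such that $d_V(b,g^rb)$ exceeds the constant in (F3), for all $b$. The position of $\partial V$ in $\mathcal C(U)$ is then within $C$ of the interval from $\operatorname{pos}(p)$ to $\operatorname{pos}(g^rp)$. It is also within $C$ of the interval from $\operatorname{pos}(q)$ to $\operatorname{pos}(g^rq)$. These intervals are infinitely far apart by Lemma 3.7. This proves the claim.

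Now twist along $\gamma$ by $z$. At each crossing of $\gamma$ with an edge, choose $p_a,q_a$ over the two leaves determined by $p$ and $q$. Since $\zeta$ is constant along these leaves, (3) holds at every crossing, with $z^{-1}$ in place of $z$ when the direction is reversed. So the twist makes the inner distance of each pair zero and preserves its outer distance. This contradicts Observation 4.1. ∎

### 4.3. A minimal component

We are left with a set $\mathcal A$ as in (2) above. Let $N$ be the union of the closures of its arcs and the bands joining them. After separating along the finite leaves through $F$, we regard $N$ as a connected compact surface embedded in $B$. It meets the edges exactly in the arcs of $\mathcal A$.

The boundary of $N$ consists of leaf segments, which meet in cusps at the centers of tripods. From each cusp an infinite half-leaf runs into $N$. There is at least one cusp, since otherwise all leaves would be closed.

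**Lemma 4.3.** *Each arc of $\mathcal A$ has a support and has no nonzero jumps. The supports form a parallel family $U$ over $N$.*

*Proof.* By Lemma 3.6, some subarc $\sigma$ has a support. Any point of an arc of $\mathcal A$ has a half-leaf which does not stop, and this half-leaf meets the interior of $\sigma$. Transporting back gives a support on a neighborhood of the point. By uniqueness, these local supports agree along each arc and correspond across bands.

A nonzero jump would be repeated at the infinitely many points of such a half-leaf. This is impossible, as the edges have finite total $\bar D$-length. ∎

Thus $\zeta$ extends continuously to the closed arcs. It is constant under transport along leaves, including the boundary leaves. Its variation defines a transverse measure $\nu$ on $N$ without atoms, and $\nu(a)>0$ for each $a\in\mathcal A$.

Define the *cost* of a path made of leaf segments and transversals to be the total $\nu$-measure of its transversals. For such a path $\beta$, from a point $u$ to a point $v$ of the closed arcs, the triangle inequality gives
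$$d\big(\zeta(u),\tau_\beta\zeta(v)\big)\le\operatorname{cost}(\beta).\tag{4}$$

The next lemma is the surface case of the shortening in [RS].

**Lemma 4.4.** *For each $\varepsilon>0$ there is an orientation-preserving homeomorphism $f$ of $N$, fixing the boundary, such that each $f(a)$, $a\in\mathcal A$, is homotopic relative to its ends to a path of cost less than $\varepsilon$.*

*Proof.* Slit $N$ along longer and longer initial segments of the half-leaves leaving the cusps. Each resulting surface $N_m$ is identified with $N$ up to isotopy, and paths in its boundary have cost zero. The transversals through its cusps cut $N_m$ into a bounded number of foliated rectangles. Their $\nu$-widths tend to zero, because the slits become dense and $\nu$ has no atoms.

There are finitely many patterns for gluing the rectangles, even with the boundary components labelled. Passing to a subsequence and renumbering, we obtain orientation-preserving homeomorphisms $N_1\to N_m$ which match the rectangles and the labels. They define homeomorphisms $f_m$ of $N$, which we isotope to fix the boundary.

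Allowing its ends to slide along the boundary, each $a$ is homotopic to a path along finitely many sides of the rectangles of $N_1$. Then $f_m(a)$ is homotopic, in the same sense, to a path along equally many sides of rectangles of $N_m$. Its cost tends to zero, and the sliding costs nothing. ∎

*Proof of Theorem 1.1.* Let $\gamma\subset N$ be a simple closed curve with holonomy $g$, and twist the bundle along $\gamma$ by $(g^U)^{\pm1}$. The family $U$ remains parallel over $N$.

Consider a fixed path $\beta$ in $N$. The new transport $\tau'_\beta$ inserts $(g^U)^{\pm1}$ at each crossing with $\gamma$. The old transport along the image of $\beta$ under the corresponding Dehn twist inserts $g^{\pm1}$ at the same places. All the maps involved carry the sets $Q(U)$ to one another and preserve inner and outer distance. By Lemma 3.3, on $Q(U)$ the new transport agrees in $\bar D_{\rm in}$ with the old transport along the twisted path. In $\bar D_{\rm out}$ it agrees with the old transport along $\beta$.

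Write the homeomorphism $f$ of Lemma 4.4 as a product of Dehn twists and their inverses. Perform the above operation for each factor in turn, using the current holonomy at each step. The number of steps does not depend on $i$. So the final transport satisfies, for $a\in\mathcal A$ and $y\in Q(U)$,
$$\bar D_{\rm in}(\tau'_ay,\tau_{f(a)}y)=0,\qquad\bar D_{\rm out}(\tau'_ay,\tau_ay)=0.$$

Choose $p_a$ and $q_a$ over interior points of $a$, so near its ends that the two omitted pieces have total measure less than $\varepsilon$. Then $\bar D_{\rm in}(p_a,q_a)>\nu(a)-\varepsilon$. By (4) and Lemma 4.4, $\bar D_{\rm in}(p_a,\tau'_aq_a)<2\varepsilon$. The outer distances are unchanged. If $3\varepsilon<\min_a\nu(a)$, this contradicts Observation 4.1. ∎

*Proof of Theorem 1.2.* Choose two boundary components of $\Sigma$ and cap off the others. This defines a homomorphism $\Gamma_\Sigma\to\mathbb Z$. It sends a positive twist to $1$ if its curve separates the two components, and to $0$ otherwise. Every homotopically nontrivial curve separates some pair, so the number of factors is bounded in terms of $\varphi$.

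The partition of the boundary components induced by a curve determines the conjugacy class of its twist. We may therefore fix the number of factors and the partition of each. By Theorem 1.1, the corresponding bundles lie in finitely many twisting classes.

Since $\Gamma_\Sigma\cong G\times\mathbb Z^n$, elementary partial conjugations lift to $\Gamma_\Sigma$, and they preserve the product. Finally, a Dehn twist in $\Gamma_\Sigma$ is determined by its partition and its image in $G$. So two factorizations with the same partitions and isomorphic bundles are simultaneously conjugate. ∎

## 5. Fillings of planar contact 3-manifolds

Let $(\Sigma,\varphi)$ support $(Y,\xi)$. A factorization as in Theorem 1.2 defines a Lefschetz fibration over the disk, whose total space is a Stein filling of $(Y,\xi)$. Its supported symplectic structure is unique up to deformation through convex structures [LVW1]. Up to this deformation equivalence, the filling is unchanged by Hurwitz moves and simultaneous conjugation. Conversely, every minimal strong filling is deformation equivalent to one of these [We], [LVW2].

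We recall Luttinger surgery, in the form given in [ADK]. Near a Lagrangian torus $\{p_1=p_2=0\}$, write the symplectic form as $dp_1\wedge dq_1+dp_2\wedge dq_2$, with $q_j\in\mathbb R/\mathbb Z$. Let $\chi$ be a function increasing from $0$ to $1$ in a small interval about the origin. Surgery in the direction $q_1$ cuts this neighborhood along $\{p_2=0\}$ and reglues by $q_1\mapsto q_1\pm\chi(p_1)$.

The case of a Dehn twist in the next lemma is well known [Au].

**Lemma 5.1.** *An elementary partial conjugation changes the filling, up to deformation, by Luttinger surgery along disjoint fibered Lagrangian tori. For a Dehn twist there is one torus, and the surgery direction lies in the fiber.*

*Proof.* Let $\gamma$ be the loop in the base enclosing the conjugated factors, and let $g$ be its monodromy. The conjugating element $z$ is either a twist about a curve $c$, or a component supported on a subsurface $W$. We take $c$ or $W$ in the interior of $\Sigma$.

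Choose an area form $d\lambda$ on $\Sigma$. By Moser's argument, we may represent $g$ by an area-preserving map which is the identity near $\partial\Sigma$ and near $c$ or $\partial W$. Since the boundary generates $H_1(\Sigma)$, the form $g^*\lambda-\lambda$ is exact. By rotating circles in thin boundary collars, we arrange that it has a primitive vanishing near $\partial\Sigma$.

The form induced by $d\lambda$ on the mapping torus $M$ of $g$ is then exact, with a primitive equal to $\lambda$ near $\partial M$. We use it over a neighborhood of $\gamma$ in the Thurston–Gompf construction of a supported symplectic form. That part of the filling becomes
$$M\times(-\delta,\delta),\qquad\omega=d\lambda+dr\wedge d\theta,$$
where $\theta\in\mathbb R/\mathbb Z$ is the coordinate on $\gamma$.

We represent $z$ by a standard twist near $c$, or by $g|_W$ extended by the identity. In either case it preserves area and commutes with $g$. Cutting along a level of $r$ and regluing fiberwise by $z^{\pm1}$ gives the fibration of the conjugated factorization. The resulting form is supported by this fibration and is unchanged near the boundary.

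If $z$ is a twist, use coordinates $(s,u)$ near $c$ with $d\lambda=du\wedge ds$. The regluing is $s\mapsto s\pm\chi(u)$. This is Luttinger surgery on $c\times\gamma$ in the direction $c$.

If $z$ is a component, let $M_W\subset M$ be the mapping torus of $g|_W$. Put $\Omega=M_W\times[-\delta',\delta']$ with $\delta'<\delta$, and let $\Phi:\Omega\to\Omega$ be the suspension flow for time $\pm\chi(r)$. This is the time-one map of a Hamiltonian depending only on $r$, so it is symplectic. On the three kinds of faces of $\Omega$ it acts as follows:

- at $r=-\delta'$, by the identity;
- at $r=\delta'$, fiberwise by $z$ or $z^{-1}$, according to the sign;
- on $\partial W\times\gamma\times[-\delta',\delta']$, by $\theta\mapsto\theta\pm\chi(r)$.

Removing $\Omega$ and regluing it by $\Phi$ does not change the symplectic manifold. So regluing only the face $r=\delta'$, by the inverse of $\Phi$, has the same result as regluing only the lateral faces by $\Phi$. The first operation is the partial conjugation. The second is Luttinger surgery on the tori $\partial W\times\gamma$ in the direction $\gamma$. ∎

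*Proof of Theorem 1.3.* Take one filling for each of the finitely many classes of Theorem 1.2. Any minimal strong filling is deformation equivalent to the fibration of a factorization in one of these classes. Now apply Lemma 5.1 to each elementary partial conjugation relating that factorization to the chosen one. ∎

We end with two cases in which fewer moves are needed.

**Corollary 5.2.** *If the page has at most five boundary components, Theorem 1.3 holds with surgeries in the fiber direction only.*

*Proof.* Such a page has no two disjoint pseudo-Anosov supports. A component of $g$ is therefore the product of $g$ with twists about curves fixed by $g$. Conjugating a subproduct by itself is a sequence of Hurwitz moves. ∎

Call a factorization of length $k$ *atoroidal* if the monodromy along every simple closed curve enclosing at least $2$ and at most $k-1$ critical values is pseudo-Anosov.

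**Corollary 5.3.** *Each $\varphi\in\Gamma_\Sigma$ has finitely many atoroidal positive factorizations, up to Hurwitz moves and simultaneous conjugation.*

*Proof.* Partial conjugation of a single factor is trivial, and that of all the factors is a simultaneous conjugation. For any other subproduct $g$, the elementary elements are $g^{\pm1}$ and central boundary twists, or products of these. So the equivalence class of an atoroidal factorization is its class under Hurwitz moves and simultaneous conjugation. Apply Theorem 1.2. ∎
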